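\documentclass[envcountsame]{llncs}
\usepackage{a4wide,amsmath,amssymb}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}\newcommand{\Ch}{\mathcal N}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\im}{im}

\begin{document}
\title{The Capacity Problem for Three-User Interference Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle
\pagestyle{plain}

\begin{abstract}
In an interference channel, several senders share a memoryless medium and each
addresses its own receiver. For two users and linear deterministic channels, the
capacity region has been known since 1982. We prove that this does not extend to
three users:
(i) It is undecidable whether a three-user linear deterministic channel over
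$\Z/16$ achieves a given triple of integer rates.
(ii) With one noisy link, the problem is undecidable for fixed alphabets.
(iii) The capacity region of the three-user interference channel has no
single-letter characterization with auxiliary variables of bounded cardinality.
Thus K\"orner's single-letterization problem has a negative answer for this
channel.
\end{abstract}

\section{Introduction}

The interference channel is one of the basic models of network information
theory \cite[Chapter~6]{EK11}. Each of several senders wants to transmit a
message to its own receiver, and each receiver also hears the other senders. The
\emph{capacity region} consists of the rates at which all can communicate
reliably at once. Ahlswede~\cite{Ahl73} expressed it as a limit over all block
lengths. What one wants instead is a \emph{single-letter characterization}: a
finite formula in the entropies of one channel use and of some auxiliary
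variables of bounded cardinality. K\"orner~\cite{Kor87} raised the question
whether such formulas always exist for multi-user problems.

For two users, the standard inner bound is that of Han and Kobayashi~\cite{HK81}.
It is not always tight~\cite{NXY15}. But El~Gamal and Costa~\cite{EC82} showed
that it is tight for the injective deterministic channels, which include all
linear channels over finite abelian groups. With three users, it can pay to
align two interfering signals~\cite{CJ08}, and codes with algebraic structure
become useful~\cite{PSP16}. Bandemer and El~Gamal~\cite{BE11} gave an inner bound
for the three-user version of the El~Gamal--Costa model. The capacity region of
this model has remained open.

The known negative results concern other settings. Capacity problems are
undecidable for channels with memory~\cite{Aga18,EP18}. Li~\cite{Li23a} proved
that solvability of network coding problems is undecidable. Closest to our work
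are the theorems of K\"uhne and Yashfe~\cite{KY22} and Yashfe~\cite{Yas25} that
one cannot recognize the limits of normalized linear rank functions or of entropy
functions. In the last three papers the number of nodes or random variables is
part of the input. To our knowledge, no such result was known for memoryless
interference channels with a bounded number of users. We show the following:
\begin{itemize}
\item For three-user linear deterministic channels over $\Z/16$, it is
$\Pi^0_1$-hard to decide whether all users can simultaneously achieve their
interference-free rates. The number three is optimal.
\item For three-user channels with rational transition probabilities, the same
holds for fixed input and output alphabets.
\item The three-user interference channel has no single-letter characterization.
This needs no unproved hypothesis, and the characterization is not assumed to be
effective.
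\end{itemize}

The reductions in \cite{KY22,Li23a,Yas25} spend new nodes or variables on every
relation of a group presentation. We have only three receivers, and a different
encoding is needed. Our starting point is the method by which Kuske, Liu, and
Lohrey~\cite{KLL10}, following Honkala~\cite{Hon06}, proved that isomorphism of
automatic equivalence relations is undecidable. They realize the values of a
polynomial as numbers of accepting runs of an automaton, and then as sizes of the
parts of one finitely described structure. Hilbert's tenth problem becomes a
question about these sizes. Here the parts will be subspaces of a code. The runs
on a word $u$ occupy a fraction of the block length that is proportional to their
number and decays exponentially with $|u|$. So all values of the polynomial fit
into one block, and finitely many matrix equations compare them.

It remains to enforce these equations with three receivers. By the theorem of
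Gowers, Green, Manners, and Tao~\cite{GGMT}, every code that aligns interference
almost perfectly is close to a subgroup. As in~\cite{CJ08}, three receivers can
make this subgroup invariant under one operator. Over $\Z/16$ there is a second
operator at no cost, because every subgroup is closed under doubling. Gelfand and
Ponomarev~\cite{GP69} observed that two commuting operators can encode arbitrarily
many, and we use a variant of this phenomenon.

\section{Preliminaries}

Logarithms are to base $2$, and $\N=\{0,1,2,\ldots\}$. By Matiyasevich's
theorem~\cite{Mat93}, there are $k$ and $d$ such that the set of polynomials in
$\Z[x_1,\ldots,x_k]$ of degree at most $d$ without a zero in $\N^k$ is
$\Pi^0_1$-complete.

A \emph{three-user interference channel} consists of finite alphabets and
transition probabilities $p(y_1,y_2,y_3\mid x_1,x_2,x_3)$. It acts independently
on successive symbols. Sender $i$ encodes a uniformly random message into its
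input sequence $X_i$, and receiver $i$ must recover this message from its output
sequence $Y_i$. The messages are independent. The capacity region is the closure
of the set of rate triples for which the average error probability can be made to
tend to zero. We call its elements \emph{achievable}. The \emph{sum capacity} is
the maximum of $R_1+R_2+R_3$ on this region. We use the following standard
description. For any number of users, one direction is Fano's inequality and the
other is random coding on blocks, treating interference as noise.

\begin{theorem}[\cite{Ahl73}]\label{thm:limit}
A triple $(R_1,R_2,R_3)$ of non-negative reals is achievable if and only if, for
$n$ in some infinite subset of $\N$, there are independent random input sequences
$X_1,X_2,X_3$ of length $n$ with $I(X_i;Y_i)\ge nR_i-o(n)$ for $i=1,2,3$.
\end{theorem}

A channel is \emph{linear deterministic over $\Z/16$} if its alphabets are powers
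of $\Z/16$ and $Y_i=\sum_jH_{ij}X_j$ for matrices $H_{ij}$. The codes may be
arbitrary. For two users, all bounds in the region of~\cite{EC82} are sums of
terms $H(fX\mid gX)$, where $X=(X_1,X_2)$ and $f,g$ are homomorphisms. Uniform
inputs maximize all these terms. Hence the region is a computable polygon with
rational vertices, and achievability is decidable.

For random variables $X,Y$ in a finite abelian group, the \emph{Ruzsa distance} is
\[
d[X;Y]=H(X'-Y')-\tfrac12H(X)-\tfrac12H(Y),
\]
where $X',Y'$ are independent copies of $X,Y$. It is symmetric and satisfies the
triangle inequality~\cite{Tao10}. Let $U_C$ be uniformly distributed on $C$. The
next theorem is the entropy form of Marton's conjecture for exponent $16$.

\begin{theorem}[\cite{GGMT}]\label{thm:pfr}
There is a constant $c$ with the following property. If $X,Y$ take values in a
finite abelian group of exponent dividing $16$, then some subgroup $C$ satisfies
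$d[X;U_C]\le c\,d[X;Y]$ and $d[Y;U_C]\le c\,d[X;Y]$.
\end{theorem}

\begin{lemma}\label{lem:image}
Let $C$ be a subgroup and $f$ a homomorphism. Then
$\bigl|H(fX)-\log|fC|\bigr|\le 2\,d[X;U_C]$. If $d[X;U_C]=0$, then $X$ is uniform
on a coset of $C$.
\end{lemma}

\begin{proof}
Put $\eta=H(X\bmod C)$ and $\theta=\log|C|+\eta-H(X)$. Both numbers are
non-negative. Since $H(X'-U_C)=\eta+\log|C|$, we have $\eta+\theta=2\,d[X;U_C]$.
This gives the second claim. The coset $X+C$ determines $fX+fC$, so
$H(fX)\le\log|fC|+\eta$. Given $X+C$ and $fX$, at most $|C\cap\ker f|$ values of
$X$ remain. So
$H(fX)\ge H(X)-\eta-\log|C\cap\ker f|=\log|fC|-\theta$.\qed
\end{proof}

A \emph{system} is a finite set of polynomial equations with integer coefficients
in non-commuting variables. It can be evaluated in any ring with $1$. An
\emph{asymptotic solution} over $\F\in\{\F_2,\Z\}$ assigns, for infinitely many
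$n$, an $n\times n$ matrix over $\F$ to each variable, such that the two sides of
each equation differ by a matrix of rank $o(n)$. Ranks of integer matrices are
taken over $\mathbb Q$. Equivalently, it is an exact solution in the ring
$\M(\F)$ of such matrix sequences modulo the ideal of sequences of rank $o(n)$.
This kind of approximation is also used in~\cite{KY22}. We suppress the index
$n$. If some variables $z_j$ ($j\in J$) are distinguished, then the solution has
\emph{profile} $y\in[0,1]^J$ if $\rank z_j=y_jn+o(n)$ for all $j\in J$.

\section{Counting Runs with Ranks}\label{sec:runs}

In this section we express the comparison of two polynomials by a system. Let
$\Sigma=\{a_1,\ldots,a_k\}$. For $u\in\Sigma^*$, let $\#u\in\N^k$ list the numbers
of occurrences of the letters in $u$. The first lemma is the run-counting lemma
of~\cite{KLL10} with a different encoding of the arguments.

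\begin{lemma}\label{lem:runs}
From a non-zero $p\in\N[x_1,\ldots,x_k]$ one can compute a non-deterministic finite
automaton $\A[p]$ that has exactly $p(\#u)$ accepting runs on each
$u\in\Sigma^*$. If $p$ is a monomial with coefficient $1$, then $\A[p]$ has a
single initial state.
\end{lemma}

\begin{proof}
For $p=1$, take one state, initial and final, with a loop for every letter. For
$p=x_i$, take an initial and a final state, both with all loops, and an
$a_i$-transition from the first to the second. Disjoint unions add the numbers of
accepting runs, and Cartesian products multiply them.\qed
\end{proof}

A \emph{signed automaton} $\A$ has a state set $Q$, a non-empty transition set
$\Delta\subseteq Q\times\Sigma\times Q$, and two sets of final states with
characteristic column vectors $\gamma^+$ and $\gamma^-$. Let $M_u$ be the
$Q\times Q$ matrix whose entry $M_u(p,q)$ counts the runs from $p$ to $q$ on $u$.
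So $M_{uv}=M_uM_v$. A row vector $y\in\R_{\ge0}^Q$ of initial weights is
\emph{good} if
\[
yM_u\gamma^-\le yM_u\gamma^+\qquad\text{for all }u\in\Sigma^*.
\]

We define a system $\E(\A)$. Its main variables are $e$, $g_a$ ($a\in\Sigma$),
$v_q$, and $b_q$ ($q\in Q$). The $b_q$ are distinguished. For square matrices
$X,Y$ of polynomials, possibly of different sizes, let $X\preceq Y$ abbreviate
the equations
\begin{equation}\label{eq:prec}
X=PYP',\qquad (Ph-hP)\,Y=0,\qquad (Ph-hP)\,g_a=0
\end{equation}
for all $h\in\{e\}\cup\{g_{a'}\mid a'\in\Sigma\}$ and $a\in\Sigma$. Here $P$ and
$P'$ are rectangular matrices of fresh variables, and a variable multiplies a
matrix entrywise. Put $K=2|\Delta|$. The system $\E(\A)$ consists of the following
equations, for all $a\in\Sigma$ and $q\in Q$:
\begin{description}
\item[(E1)] $b_q=ev_q$ and $b_q^2=b_q$.
\item[(E2)] $X_{a,q}\preceq Y_{a,q}$ and $Y_{a,q}\preceq X_{a,q}$, where
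$X_{a,q}=\diag(g_av_q,\ldots,g_av_q)$ has size $K$ and
$Y_{a,q}=\diag(M_a(p,q)\,v_p)_{p\in Q}$.
\item[(E3)] $\diag(\gamma^-_pv_p)_{p\in Q}\preceq\diag(\gamma^+_pv_p)_{p\in Q}$.
\end{description}

\begin{lemma}\label{lem:sound}
If $\E(\A)$ has an asymptotic solution over $\F_2$ with profile $y$, then $y$ is
good.
\end{lemma}

\begin{proof}
For $u\in\Sigma^*$, let $g_u$ be the product of the $g_a$ along $u$, so that
$g_{ua}=g_ug_a$. After passing to a subsequence, the countably many limits
$\rho(u)_q=\lim_n\rank(eg_uv_q)/n$ exist.

Suppose that $X\preceq Y$ holds in $\M(\F_2)$. In the product $Peg_uY$ we move $P$
to the right, one factor at a time. The third equation of \eqref{eq:prec}
justifies every step but the last, and the second equation justifies the last.
Therefore $eg_uX=eg_uPYP'=P(eg_uY)P'$, and
$\rank(eg_uX)\le\rank(eg_uY)+o(n)$.

Now (E1) gives $\rho(\varepsilon)=y$, and (E2) gives $K\rho(ua)=\rho(u)M_a$. Hence
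$\rho(u)=K^{-|u|}yM_u$. Finally, (E3) gives
$\rho(u)\gamma^-\le\rho(u)\gamma^+$.\qed
\end{proof}

\begin{lemma}\label{lem:complete}
If $y$ is good and $\|y\|_1\le1/4$, then $\E(\A)$ has an asymptotic solution over
$\Z$ in which each $b_q$ is a diagonal $0/1$-matrix of rank $\lfloor ny_q\rfloor$.
\end{lemma}

\begin{proof}
Put $\mu_{q,u}=K^{-|u|}(yM_u)_q$. Since
$\sum_{|u|=\ell}\|yM_u\|_1\le|\Delta|^\ell\|y\|_1$, we have
\[
\sum_{q,u}(|u|+1)\,\mu_{q,u}\le\|y\|_1\sum_{\ell\ge0}(\ell+1)2^{-\ell}\le1 .
\]
So we can select among the basis vectors of $\Z^n$, for every pair $(q,u)$,
exactly $\lfloor n\mu_{q,u}\rfloor$ \emph{chains} of $|u|+1$ vectors, all chains
being disjoint. Label the vectors of such a chain by the prefixes of $u$, and order
them by the length of their labels. The vector labelled $u$ is the \emph{top}.

Let $g_a$ map a vector with label $u'a$ to the vector with label $u'$ in the same
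chain, and all other basis vectors to $0$. Let $e$ be the coordinate projection
onto the vectors labelled $\varepsilon$. Let $v_q$ be the coordinate projection
onto the tops of the chains with state $q$. Then $b_q=ev_q$ is as required, and
(E1) holds.

Consider a condition $X\preceq Y$ from (E2) or (E3). Both $X$ and $Y$ are partial
permutation matrices, acting on several copies of $\Z^n$. Call the basis vectors
in their images \emph{marks}. In each copy, a chain contains at most one mark, and
this mark is the top or lies directly below it. The numbers of marks with label
$u$ in $X_{a,q}$ and $Y_{a,q}$ are
\[
K\lfloor n\mu_{q,ua}\rfloor\quad\text{and}\quad
\sum_pM_a(p,q)\lfloor n\mu_{p,u}\rfloor .
\]
Without rounding they would be equal. In (E3) the numbers are
$\sum_p\gamma^-_p\lfloor n\mu_{p,u}\rfloor$ and
$\sum_p\gamma^+_p\lfloor n\mu_{p,u}\rfloor$. Without rounding the first would be at
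most the second, because $y$ is good. The total rounding error is at most a
constant times $\sum_{q,u}\min(1,n\mu_{q,u})$, which is $o(n)$ by dominated
convergence. In every case we can therefore match all but $o(n)$ marks of $X$
injectively with marks of $Y$ that have the same label.

Let a mark $\xi$ of $X$ be matched with the mark $\zeta$ of $Y$. Let $P$ map
$\zeta$ and the vectors below it to $\xi$ and the vectors below it, preserving
labels. Let $P'$ map the basis vector that $X$ sends to $\xi$ to the basis vector
that $Y$ sends to $\zeta$. On all other basis vectors $P$ and $P'$ vanish. Then
$X-PYP'$ has $o(n)$ non-zero columns. Moreover, $Ph-hP$ vanishes on every basis
vector, except possibly on a top that lies directly above a mark of $Y$. Such a
top is neither a mark of $Y$ nor in the image of any $g_a$. So the other equations
in \eqref{eq:prec} hold exactly.\qed
\end{proof}

\begin{proposition}\label{prop:system}
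From $f\in\Z[x_1,\ldots,x_k]$ one can compute a system $\E_f$ such that:
\begin{enumerate}
\item If $f$ has no zero in $\N^k$, then $\E_f$ has an asymptotic solution over
$\Z$.
\item If $f$ has a zero in $\N^k$, then $\E_f$ has no asymptotic solution over
$\F_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $f^2-1=p^+-p^-$ with non-zero $p^+,p^-\in\N[x_1,\ldots,x_k]$. Let $\A$ be
the disjoint union of $\A[p^+]$ and $\A[p^-]$, with their final states as
$\gamma^+$ and $\gamma^-$. Let $\iota$ be the characteristic vector of the initial
states. By Lemma~\ref{lem:runs}, $\iota$ is good if and only if $f$ has no zero in
$\N^k$.

Put $L=4|Q|$ and fix an initial state $q_0$. We obtain $\E_f$ by adding the
following equations to $\E(\A)$, with fresh variables $s,s',s_j,s_j'$ each time:
\[
b_q=0\ \ (q\text{ not initial}),\qquad
b_q=s\,b_{q'}s'\ \ (q,q'\text{ initial}),\qquad
1=\sum_{j=1}^Ls_jb_{q_0}s_j' .
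\]
If $\iota$ is good, apply Lemma~\ref{lem:complete} to $\iota/L$. Partial
permutation matrices then solve the new equations, the last one up to rank less
than $L$. Conversely, take an asymptotic solution over $\F_2$ and pass to a
subsequence that has a profile. The new equations force this profile to be
$c\iota$ with $c\ge1/L$. By Lemma~\ref{lem:sound}, $\iota$ is good.\qed
\end{proof}

\section{Invariant Graphs}\label{sec:graphs}

Next we replace an arbitrary system by two invariance conditions. Let $\Lambda$ be
a ring. The \emph{graph} of $\Phi\in\Lambda^{m\times m}$ is
$\{(u,\Phi u)\mid u\in\Lambda^m\}$. An integer matrix
$t=\left(\begin{smallmatrix}t_{11}&t_{12}\\t_{21}&t_{22}\end{smallmatrix}\right)$
with $m\times m$ blocks acts on the pairs $(u,w)\in\Lambda^m\times\Lambda^m$. It
maps the graph of $\Phi$ into itself if and only if the Riccati expression
\begin{equation}\label{eq:ric}
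\Ric_t(\Phi)=\Phi t_{11}+\Phi t_{12}\Phi-t_{21}-t_{22}\Phi
\end{equation}
vanishes.

By naming subterms, we may assume that a system has variables $z_1,\ldots,z_r$ and
only equations of the forms $z_iz_j=z_l$ and $c_0+\sum_ic_iz_i=0$. In every ring,
this leaves the solutions unchanged on the original variables.

\begin{lemma}\label{lem:two}
From such a system $\E$ one can compute $m\ge r$, matrices
$\alpha,\beta\in\Z^{2m\times2m}$, and an $m\times m$ matrix $\Phi(z)$ whose entries
are variables or $0$, such that:
\begin{enumerate}
\item Over every ring, $\Ric_\alpha(\Phi)=\Ric_\beta(\Phi)=0$ if and only if
$\Phi=\Phi(z)$ for a solution $z$ of $\E$.
\item For $i\le r$, row $i$ of $\Phi(z)$ has $z_i$ on the diagonal and $0$
elsewhere.
\end{enumerate}
\end{lemma}

\begin{proof}
We first allow any number of matrices. Take coordinates
$u_1,\ldots,u_{2r},w_1,\ldots,w_{2r}$ and define $\Phi_0(z)$ by
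\[
w_i=z_iu_i,\qquad w_{r+i}=z_iu_{r+1}\qquad(1\le i\le r).
\]
Divide the coordinates into blocks. Block $i$ is $(u_i,w_i)$ for $1\le i\le r$,
block $0$ is $(u_{r+1},w_{r+1},\ldots,w_{2r})$, and the remaining coordinates form
a last block. Let $t_1,\ldots,t_s$ be the following maps. In (b)--(d), all blocks
of the image other than the named one are zero.
\begin{enumerate}
\item[(a)] The projections onto the blocks.
\item[(b)] For each $i$, the map that writes $(u_{r+1},w_{r+i})$ into block $i$.
\item[(c)] For each equation $z_iz_j=z_l$, the map that writes
$(w_{r+j},w_{r+l})$ into block $i$.
\item[(d)] For each equation $c_0+\sum_ic_iz_i=0$, the map that writes
$(0,\,c_0u_{r+1}+\sum_ic_iw_{r+i})$ into block~$1$.
\end{enumerate}
A graph is invariant under (a) if and only if it has the form $w_i=z_i'u_i$,
$w_{r+i}=z_iu_{r+1}$. Invariance under (b) then means $z_i'=z_i$, and invariance
under (c) and (d) means that $z$ solves $\E$.

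We reduce to two matrices by a standard device. Take $s+3$ copies of the space,
let $E_{ij}$ be the matrix units of size $s+3$, and let $\alpha$ permute the
copies cyclically. Put
\[
\beta=(E_{12}+E_{23})\otimes1+\sum_{l=1}^sE_{1,l+3}\otimes t_l .
\]
Then $\beta^2=E_{13}\otimes1$. Multiplying on both sides by powers of $\alpha$
gives every $E_{ij}\otimes1$. So $\alpha$ and $\beta$ generate the same ring as all
$E_{ij}\otimes1$ and $E_{ij}\otimes t_l$ together. A graph is invariant under this
ring if and only if it consists of $s+3$ copies of one graph that is invariant
under $t_1,\ldots,t_s$. We can thus take $m=2r(s+3)$ and
$\Phi(z)=\diag(\Phi_0(z),\ldots,\Phi_0(z))$.\qed
\end{proof}

\section{Linear Channels}\label{sec:channels}

Fix a system $\E$ with distinguished variables $z_j$ ($j\in J$). We assume that
$\E$ implies $z_j^2=z_j$ for $j\in J$. The set $J$ may be empty. For
$y\in[0,1]^J$ we will construct a channel $\Ch(\E,y)$ and an integer $R$ with the
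following properties:
\begin{description}
\item[(P1)] Suppose that $\E$ has an asymptotic solution over $\Z$ with profile
$y$ in which the $z_j$ ($j\in J$) are diagonal $0/1$-matrices. Then $(R,R,R)$ is
achievable.
\item[(P2)] If $(R,R,R)$ is achievable, then $\E$ has an asymptotic solution over
$\F_2$ with profile $y$.
\end{description}
For $J=\emptyset$ the channel will be deterministic. The general case is needed
in Section~\ref{sec:fixed}.

\subsection{Construction of the channel}

Take $m,\alpha,\beta$ from Lemma~\ref{lem:two}, and put
\[
B=(\Z/4)^m\times(\Z/16)^m,\qquad A=B\times B,\qquad R=\log|B|=6m .
\]
We write $x\in A$ as $(u,w)$ with $u=(u',u'')$ and $w=(w',w'')$. We also write
$x'=(u',w')\in(\Z/4)^{2m}$ and $x''=(u'',w'')\in(\Z/16)^{2m}$. Define
endomorphisms $T$ and $G$ of $A$ by
\[
(Tx)'=2\alpha x'+(x''\bmod4),\qquad (Tx)''=2\beta x'',\qquad G(u,w)=(0,u).
\]
For $s\in\{0,1\}^J$ let $G_s(u,w)=(0,\tilde u)$, where $\tilde u$ agrees with $u$
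except that, for $j\in J$,
\[
\tilde u''_j=\begin{cases}w''_j&\text{if }s_j=1,\\
u''_j-w''_j&\text{if }s_j=0.\end{cases}
\]
All three input alphabets of $\Ch(\E,y)$ are $A$. At each use, the channel draws
$S\in\{0,1\}^J$ with independent bits and $\Pr[S_j=1]=y_j$. Its outputs are
\begin{align*}
Y_1&=(S,\ G_SX_1+X_2+X_3),\\
Y_2&=GX_2+X_1+X_3,\\
Y_3&=GX_3+X_1+TX_2 .
\end{align*}
We use the same notation for blocks of length $n$, on which the maps act symbol by
symbol. For independent inputs,
\begin{equation}\label{eq:mi}
\begin{aligned}
I(X_1;Y_1)&=H(Y_1\mid S)-H(X_2+X_3)&&\le H(G_SX_1\mid S),\\
I(X_2;Y_2)&=H(Y_2)-H(X_1+X_3)&&\le H(GX_2),\\
I(X_3;Y_3)&=H(Y_3)-H(X_1+TX_2)&&\le H(GX_3).
\end{aligned}
\end{equation}
The right-hand sides are at most $nR$. Each user attains the rate $R$ if the
others are silent. So $(R,R,R)$ is achievable if and only if interference causes
no loss, and also if and only if the sum capacity is $3R$.

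For an endomorphism $\Phi$ of $B^n$ with graph $\Gamma\le A^n$, define
$\Ric_T(\Phi)$ by \eqref{eq:ric}. The map $(u,w)\mapsto\Phi u-w$ has kernel
$\Gamma$ and sends $T(u,\Phi u)$ to $\Ric_T(\Phi)u$. Hence
\begin{equation}\label{eq:index}
|\Gamma+T\Gamma|=2^{nR}\,|\im\Ric_T(\Phi)| .
\end{equation}
For a state sequence $s$ of length $n$ and $j\in J$, let $D_j$ be the diagonal
$n\times n$ matrix that lists the $j$-th bits of $s$. For an $n\times n$ matrix
$z_j$, put
\begin{equation}\label{eq:L}
L_j=D_jz_j+(1-D_j)(1-z_j).
\end{equation}

\subsection{Achievability}

\begin{lemma}\label{lem:P1}
Property (P1) holds.
\end{lemma}

\begin{proof}
We first move the solution into general position. Choose
$V\in\mathrm{GL}_n(\F_2)$ uniformly at random. This group is generated by
elementary matrices, so $V$ lifts to $\mathrm{GL}_n(\Z)$. Conjugating all
variables by the lift gives another asymptotic solution. Modulo $2$, each $z_j$
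($j\in J$) is now an idempotent whose image and kernel are uniformly distributed
among the subspaces of their dimensions, and
\[
\ker L_j=(\im z_j\cap\ker D_j)\oplus(\ker z_j\cap\im D_j).
\]
A random $a$-dimensional subspace of $\F_2^n$ meets a fixed $b$-dimensional one in
at most $1+2^{a+b-n}$ vectors on average. By Jensen's inequality, the expected
dimension of the intersection is at most $1+\max(0,a+b-n)$. The expectation of
$\dim\ker L_j$ over $V$ and $S$ is therefore at most
$2+\mathbb E|\rank z_j-\rank D_j|=o(n)$. Fix $V$ such that the expectation of
$\sum_j\dim\ker L_j$ over $S$ is $o(n)$.

Let the integer matrix $\Phi(z)$ act on both factors of $B^n$. Let $\Gamma$ be the
graph of this endomorphism $\Phi$, and let $X_1,X_2,X_3$ be independent and uniform
on $\Gamma$. Since $\Phi(z)$ commutes with reduction modulo $4$,
\[
\Ric_T(\Phi)=\diag\bigl(2\Ric_\alpha(\Phi(z)),\,2\Ric_\beta(\Phi(z))\bigr).
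\]
Both blocks have rank $o(n)$ by Lemma~\ref{lem:two} for the ring $\M(\Z)$. So
their images are generated by $o(n)$ elements, and \eqref{eq:index} gives
$H(X_1+TX_2)=nR+o(n)$. The sums $X_2+X_3$ and $X_1+X_3$ are uniform on $\Gamma$ and
have entropy $nR$.

We have $A^n=\Gamma\oplus(0\times B^n)$. Hence $Y_2$ and $Y_3$ are uniform on
$A^n$, and $H(Y_1\mid S)=nR+H(G_SX_1\mid S)$. By Lemma~\ref{lem:two}(2), $G_s$
maps $(u,\Phi u)$ to $(0,\tilde u)$, where $\tilde u$ arises from $u$ by applying
$L_j$ to $u''_j$ for each $j\in J$. If $L_j$ has a kernel of dimension $\kappa$
modulo $2$, then its kernel modulo $16$ has at most $16^\kappa$ elements. So
$H(G_SX_1\mid S)=nR-o(n)$. By \eqref{eq:mi}, all three mutual informations are
$nR-o(n)$, and Theorem~\ref{thm:limit} applies.\qed
\end{proof}

\subsection{Converse}

We now start from arbitrary codes and recover a graph.

\begin{lemma}\label{lem:graph}
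Suppose that $(R,R,R)$ is achievable. Then for infinitely many $n$ there are an
endomorphism $\Phi$ of $B^n$ with graph $\Gamma$ and a state sequence $s$ such that
\[
|\im\Ric_T(\Phi)|=2^{o(n)},\qquad |G_s\Gamma|=2^{nR-o(n)},\qquad
\rank D_j=y_jn+o(n)\quad(j\in J).
\]
\end{lemma}

\begin{proof}
Take $X_1,X_2,X_3$ from Theorem~\ref{thm:limit}. Since $\log|A^n|=2nR$,
\eqref{eq:mi} yields
\begin{align}
H(X_2+X_3),\ H(X_1+X_3),\ H(X_1+TX_2)&\le nR+o(n),\label{eq:upper}\\
H(G_SX_1\mid S),\ H(GX_2),\ H(GX_3)&\ge nR-o(n).\label{eq:lower}
\end{align}
The function $nR-H(G_sX_1)+\sum_j|\rank D_j-y_jn|$ of $s$ is a sum of non-negative
terms and has expectation $o(n)$. Fix $s$ at which it is $o(n)$.

\medskip\noindent
\emph{Claim 1.} There is a subgroup $C\le A^n$ such that $C$, $GC$, $G_sC$, and
$C+TC$ all have order $2^{nR+o(n)}$.

\medskip\noindent
By \eqref{eq:lower}, each $X_i$ has entropy at least $nR-o(n)$. So
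\eqref{eq:upper} shows that $d[X_1;-X_3]$ and $d[X_2;-X_3]$ are $o(n)$. Hence
$d[X_1;X_2]=o(n)$. Theorem~\ref{thm:pfr} gives $C$ with $d[X_i;U_C]=o(n)$ for
$i=1,2$. Lemma~\ref{lem:image} shows that $GC$ and $G_sC$ have order at least
$2^{nR-o(n)}$. Moreover,
\[
d[(X_1,X_2);U_{C\times C}]=d[X_1;U_C]+d[X_2;U_C]=o(n).
\]
Apply Lemma~\ref{lem:image} to the map $(x_1,x_2)\mapsto x_1+Tx_2$. With
\eqref{eq:upper} we get $|C+TC|\le2^{nR+o(n)}$. Since
$|GC|,|G_sC|\le|C|\le|C+TC|$, Claim~1 follows.

\medskip\noindent
\emph{Claim 2.} There are a graph $\Gamma$ and a subgroup $F$ of order $2^{o(n)}$
with $\Gamma\subseteq C+F$.

\medskip\noindent
Let $U=\{u\mid\exists w:(u,w)\in C\}$ and $W=\{w\mid(0,w)\in C\}$. Then
$|U|=|GC|$ and $|U||W|=|C|$. So the index of $U$ in $B^n$ and the order of $W$ are
at most $2^\delta$ for some $\delta=o(n)$.

Consider one of the two factors $(\Z/4)^{mn}$ and $(\Z/16)^{mn}$ of $B^n$. By the
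Smith normal form, every subgroup of this factor is generated by multiples of the
vectors of a suitable basis. Thus $U$ contains all but at most $\delta$ vectors of
some basis of the factor. Likewise, the projection of $W$ to the factor lies in
the span of at most $\delta$ vectors of some basis. Doing this for both factors, we
obtain decompositions
\[
B^n=U_0\oplus U_1=W_0\oplus W_1,\qquad U_0\subseteq U,\quad W\subseteq W_1,\quad
|U_1|,|W_1|\le64^\delta .
\]
For $u\in U_0$ choose $(u,w)\in C$, and let $\Phi u$ be the $W_0$-component of $w$.
This is a well-defined homomorphism because $W\subseteq W_1$. Extend it by $0$ on
$U_1$. Its graph lies in $C+(U_1\times W_1)$, which proves Claim~2.

\medskip\noindent
Now $\Gamma+T\Gamma\subseteq C+TC+F+TF$. By Claim~1 and \eqref{eq:index}, the image
of $\Ric_T(\Phi)$ has order $2^{o(n)}$. Finally, $|\Gamma|=2^{nR}$, so $\Gamma$ has
index $2^{o(n)}$ in $C+F$. Therefore
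$|G_s\Gamma|\ge2^{-o(n)}|G_sC|=2^{nR-o(n)}$.\qed
\end{proof}

The next proof shows why we work modulo $16$: invariance under the single map $T$
splits into invariance under $\alpha$ and under $\beta$.

\begin{lemma}\label{lem:P2}
Property (P2) holds.
\end{lemma}

\begin{proof}
Take $\Phi$ and $s$ from Lemma~\ref{lem:graph}, and pass to the quotient
$B^n/4B^n=(\Z/4)^{mn}\times(\Z/4)^{mn}$. Every homomorphism from $\Z/4$ to $\Z/16$
takes values in the multiples of $4$. So $\Phi$ and the four blocks $T_{il}$ of $T$
induce the maps
\[
\begin{pmatrix}\Phi'&\Psi\\0&\Phi''\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}2\alpha_{il}&\delta_{il}\\0&2\beta_{il}\end{pmatrix},
\]
where $\delta_{il}$ is the identity for $i=l$ and zero otherwise. Substituting
these into \eqref{eq:ric}, we see that $\Ric_T(\Phi)$ induces
\[
\begin{pmatrix}2\Ric_\alpha(\Phi')&\ \ \Phi'-\Phi''+2\Theta\\
0&\ \ 2\Ric_\beta(\Phi'')\end{pmatrix}
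\]
for some matrix $\Theta$. Its image has order $2^{o(n)}$, and so has the image of
each block. For a matrix $M$ over $\Z/4$, the image of $2M$ has order
$2^{\rank(M\bmod2)}$. Thus $\Ric_\alpha(\Phi')$, $\Ric_\beta(\Phi'')$, and
$\Phi'-\Phi''$ all have rank $o(n)$ modulo $2$. Over the ring $\M(\F_2)$ we
conclude that $\Ric_\alpha(\Phi'')=\Ric_\beta(\Phi'')=0$. By Lemma~\ref{lem:two},
$\Phi''=\Phi(z)$ over this ring, where $z$ is an asymptotic solution of $\E$.

It remains to find the profile. Let $j\in J$. The group $G_s\Gamma$ has index
$2^{o(n)}$ in $0\times B^n$. So its projection to the coordinates
$\tilde u''_j\bmod2$ has codimension $o(n)$ in $\F_2^n$. On $\Gamma$ we have
$w''=\Phi''u''$ modulo $2$. By Lemma~\ref{lem:two}(2), this means $w''_j=z_ju''_j$
up to a map of rank $o(n)$. Hence $\rank L_j=n-o(n)$, and \eqref{eq:L} gives
\[
\rank z_j\ge\rank D_j-o(n),\qquad\rank(1-z_j)\ge n-\rank D_j-o(n).
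\]
Sylvester's inequality gives
$\rank z_j+\rank(1-z_j)\le n+\rank(z_j-z_j^2)=n+o(n)$. Therefore
$\rank z_j=\rank D_j+o(n)=y_jn+o(n)$.\qed
\end{proof}

\begin{theorem}\label{thm:det}
Achievability of a given integer rate triple is $\Pi^0_1$-hard for three-user
linear deterministic interference channels over $\Z/16$. So is the question
whether the sum capacity equals the sum of the three interference-free capacities.
\end{theorem}

\begin{proof}
Given $f$, apply the construction to the system $\E_f$ of
Proposition~\ref{prop:system}, with $J=\emptyset$. By (P1) and (P2), the triple
$(R,R,R)$ is achievable if and only if $f$ has no zero in $\N^k$.

The channel is given by endomorphisms of $A$. This group is both a quotient and a
subgroup of $(\Z/16)^{4m}$. Compose each input with the quotient map and each
output with the embedding. This preserves the capacity region, and the new channel
is given by matrices over $\Z/16$.\qed
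\end{proof}

These channels belong to the deterministic model of~\cite{BE11}, since addition is
injective in each argument.

\section{Channels over Fixed Alphabets}\label{sec:fixed}

We now move the coefficients of the polynomial from the automaton to the
transition probabilities. For a real polynomial $p=\sum_\nu p_\nu x^\nu$, let
$\|p\|_1=\sum_\nu|p_\nu|$.

\begin{proposition}\label{prop:family}
For all $k,d\ge1$ there are alphabets and an integer $R$ with the following
property. To each $p\in\R[x_1,\ldots,x_k]$ of degree at most $d$ with
$\|p\|_1\le1/4$ there corresponds a channel $\Ch_p$ over these alphabets such that
\[
p\ge0\text{ on }\N^k
\iff(R,R,R)\text{ is achievable for }\Ch_p
\iff\Ch_p\text{ has sum capacity }3R .
\]
The transition probabilities of $\Ch_p$ are fixed integer polynomials in the
numbers $\max(\pm p_\nu,0)$.
\end{proposition}

\begin{proof}
Let $\A$ be the disjoint union of a positive and a negative copy of $\A[x^\nu]$ for
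each monomial of degree at most $d$. The final states of these copies define
$\gamma^+$ and $\gamma^-$, respectively. Let $y$ give weight $\max(p_\nu,0)$ to the
initial state of the positive copy, weight $\max(-p_\nu,0)$ to that of the
negative copy, and weight $0$ to all other states. Then $\|y\|_1=\|p\|_1$ and
$yM_u(\gamma^+-\gamma^-)=p(\#u)$. So $y$ is good if and only if $p\ge0$ on $\N^k$.

Put $\Ch_p=\Ch(\E(\A),y)$. Only the distribution of $S$ depends on $p$. If $y$ is
good, then $(R,R,R)$ is achievable by Lemma~\ref{lem:complete} and (P1). The
converse follows from (P2) and Lemma~\ref{lem:sound}.\qed
\end{proof}

\begin{theorem}\label{thm:fixed}
There are fixed alphabets and a fixed rate triple whose achievability is
$\Pi^0_1$-hard for three-user interference channels with rational transition
probabilities.
\end{theorem}

\begin{proof}
Take $k$ and $d$ from Matiyasevich's theorem. Apply Proposition~\ref{prop:family}
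with degree $2d$ to small positive rational multiples of $f^2-1$.\qed
\end{proof}

To exclude single-letter formulas, we use a generous definition. Say that the
capacity region has a \emph{single-letter characterization} if, for each choice of
alphabets, the set of pairs (channel, achievable triple) is first-order definable
with parameters in $(\R;+,\times,\exp)$. The same definition applies to the sum
capacity. It covers every finite system of inequalities between entropies of
boundedly many channel uses and of auxiliary variables, provided the cardinalities
of the latter are bounded in terms of the alphabets. It also covers unions and
intersections over the distributions of these variables, convex hulls, and
closures. The cardinality bound cannot be dropped: without it, Li~\cite{Li23b} has
given first-order descriptions of the capacity regions of very general networks.

\begin{theorem}\label{thm:single}
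Neither the capacity region nor the sum capacity of the three-user interference
channel has a single-letter characterization.
\end{theorem}

\begin{proof}
Use Proposition~\ref{prop:family} with $k=1$ and $d=2$. For real $t\ge0$ let
\[
p_t(x)=\frac{(x-t)(x-t-1)}{4(t+1)(t+2)} .
\]
Then $\|p_t\|_1=1/4$, and the transition probabilities of $\Ch_{p_t}$ are rational
functions of $t$. We have $p_t\ge0$ on $\N$ if and only if the open interval
$(t,t+1)$ contains no integer, that is, if and only if $t\in\N$. A single-letter
characterization would therefore define $\N$ in $(\R;+,\times,\exp)$. But by
Wilkie's theorem~\cite{Wil96}, every subset of $\R$ definable in this structure is
a finite union of points and intervals.\qed
\end{proof}

\section{Conclusion}

For linear deterministic interference channels over $\Z/16$, achievability is
decidable with two users and undecidable with three. For general three-user
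channels it is undecidable even over fixed alphabets, and no single-letter
characterization exists. Our results do not decide whether the capacity can be
approximated algorithmically to any given precision. They also leave open the
general two-user channel, and three-user linear channels over a field.

We finish with a consequence for Ahlswede's formula. Even for a linear
deterministic channel, its limit need not be reached at any block length.

\begin{corollary}
There is a three-user linear deterministic channel over $\Z/16$ whose sum capacity
is strictly larger than $\frac1n\sum_iI(X_i;Y_i)$ for every $n$ and all
independent inputs of length $n$.
\end{corollary}

\begin{proof}
Consider the channels with alphabet $A$ from the proof of Theorem~\ref{thm:det}.
Suppose that $\sum_iI(X_i;Y_i)=3nR$ for some $n$. Then \eqref{eq:upper} and
\eqref{eq:lower} hold without error terms, so $d[X_1;-X_3]=d[X_2;-X_3]=0$. By
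Theorem~\ref{thm:pfr} and Lemma~\ref{lem:image}, each $X_i$ is uniform on a coset.
For each $n$ there are finitely many such inputs, and their mutual informations
are computable integers. So the set of $f$ for which $3R$ is attained at some block
length is recursively enumerable. It is contained in the set of $f$ without zeros
in $\N^k$, which is not recursively enumerable. Any $f$ in the difference gives the
required channel.\qed
\end{proof}

\end{document}
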